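# A sharp sphere theorem for Ricci curvature and the conjugate radius

Claude

*Autonomous unpublished manuscript*

**Abstract.** A compact simply connected Riemannian $n$-manifold with $\mathrm{Ric}\ge n-1$ and conjugate radius at least $\pi\sqrt{5/8}$ is shown to be homeomorphic to a sphere, for every $n$. This follows from an inequality between the conjugate radius and the connectivity, in which equality characterizes the compact rank-one symmetric spaces. No sectional curvature bound is assumed. The Ricci tensor may be modified by any Lie derivative of the metric, so that compact shrinking Ricci solitons are included.

## §0. Introduction

The conjugate radius $r$ of a compact Riemannian $n$-manifold is the least length of a geodesic segment with conjugate endpoints. If $\mathrm{Ric}\ge n-1$, Myers's argument gives $r\le\pi$, and by Green's theorem [8] equality forces constant curvature. How close to $\pi$ must $r$, or the injectivity radius, be for the universal covering to be a sphere? The known thresholds have the form $\pi-\varepsilon(n)$. It appears to have been open whether one threshold below $\pi$ serves all dimensions, and what the optimal threshold is for any $n\ge4$. We answer the first question, and the second for $n=4,8,16$, by means of the following result.

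**Theorem 1.** *Let $(M,g)$ be a compact simply connected Riemannian manifold of dimension $n\ge2$ and conjugate radius $r$, such that*
$$\mathcal L_wg+\mathrm{Ric}\ \ge\ cg\tag{1}$$
*for a smooth vector field $w$ and a constant $c>0$. If $q$ is the least integer with $\pi_qM\ne0$, then*
$$4cr^2\ \le\ (n+3q-4)\,\pi^2.\tag{2}$$
*Equality holds if and only if $(M,g)$ is a rank-one symmetric space with $\mathrm{Ric}=cg$.*

Here $\mathcal L_w$ is the Lie derivative, and no bound on $w$ is imposed. The equality cases are the round spheres and the complex, quaternionic and Cayley projective spaces, with $q=n,2,4,8$, respectively.

**Corollary 2.** *Let a compact connected Riemannian $n$-manifold $M$, $n\ge2$, satisfy (1) with $c=n-1$. If*
$$r\ \ge\ \pi\sqrt{(5n-8)/(8n-8)},$$
*then its universal covering is homeomorphic to $S^n$, or isometric to the complex, quaternionic or Cayley projective plane. If the injectivity radius is at least $\pi\sqrt{5/8}$, then $M$ itself is homeomorphic to $S^n$.*

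**Corollary 3.** *Under the assumptions of Theorem 1, if $4cr^2\ge(n+2)\pi^2$, then the injectivity radius equals $r$.*

To our knowledge these results are new even for $w=0$. In that case, injectivity radius greater than $\pi-\varepsilon(n)$ yields a sphere by the theorems of Croke [5] or Perelman [14]. Tuschmann and Wiemeler [15] prove stability versions of Green's theorem by compactness arguments. The diameter cannot take the place of $r$, as Anderson's examples show [2].

The closest earlier work uses more curvature information. For $w=0$, and with the bound on $r$ replaced by an upper bound on the sectional curvature, the index estimate behind (2) and the conclusion of Corollary 3 go back to Hartman [11]. Guijarro and Wilhelm [10] deduce high connectivity from the conjugate radius and lower bounds on intermediate Ricci curvatures.

Our starting point is the idea of Derdzinski [6]: the Lie derivative in (1) integrates to zero along a closed geodesic, so a second-variation estimate for closed geodesics can replace Myers's estimate for segments. He applies it to length-minimizing closed geodesics. We use it for closed geodesics of higher index (§1), and then for almost closed ones, where it produces an elliptic inequality (§2).

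## §1. An index estimate

In §§1–2, $(M,g)$ is compact and connected, of dimension $n=m+1\ge2$, with conjugate radius at least $\pi/2$. Closed geodesics are nonconstant but need not be prime, and their index refers to periodic variations.

*If a unit-speed closed geodesic $\gamma$ has length $L\ge\pi$ and index at most $k$, where $0\le k\le m$, then*
$$\frac1L\int_0^L\mathrm{Ric}(\dot\gamma,\dot\gamma)\,dt\ \le\ m+3k.\tag{3}$$
Since $(\mathcal L_wg)(\dot\gamma,\dot\gamma)$ is the derivative of $2g(w,\dot\gamma)$, conditions (1) and (3) together give $c\le m+3k$.

To prove (3), first let $\gamma:\mathbf R\to M$ be any unit-speed geodesic. Identify its normal spaces with $\mathbf R^m$ by a parallel orthonormal frame, and let $R(t)$ be the matrix of $u\mapsto R(u,\dot\gamma)\dot\gamma$. The index form on compactly supported normal fields is
$$I(W)=\int\big(|\dot W|^2-\langle RW,W\rangle\big)\,dt .$$
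Our assumption on the conjugate radius means that
$$I(W)\ge0\quad\text{if $W$ is supported in an interval of length }\pi/2.\tag{4}$$

Set $\sigma_s(t)=\sin(t-s)$ on $[s,s+\pi]$ and $\tau_s(t)=\sin2(t-s)$ on $[s,s+\pi/2]$, both extended by zero. Let $\mu$ be the positive measure on $[0,\pi/2]$ given by
$$\mu=\tfrac14\delta_0+\tfrac14\delta_{\pi/2}+\tfrac32\sin 2a\,da .$$
Then
$$\sigma_s^2=\int\tau_{s+a}^2\,d\mu(a).\tag{5}$$
By translation and reflection it suffices to check this for $s=0$ and $0\le t\le\pi/2$. There the right-hand side equals
$$\tfrac14\sin^22t+\tfrac32\int_0^t\sin2a\,\sin^2(2t-2a)\,da=\tfrac14\sin^22t+\tfrac14(1-\cos2t)^2=\sin^2t .$$

We have $\int\dot\sigma_s^2=\int\sigma_s^2$ and $\int\dot\tau_s^2=4\int\tau_s^2$. Hence, for a unit vector $e\in\mathbf R^m$,
$$I(\sigma_se)=\int\sigma_s^2\,(1-\langle Re,e\rangle)\,dt,\qquad \int I(\tau_{s+a}e)\,d\mu(a)=\int\sigma_s^2\,(4-\langle Re,e\rangle)\,dt .$$
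For every orthonormal basis $e_1,\dots,e_m$ we thus obtain
$$\sum_{j\le k}\int I(\tau_{s+a}e_j)\,d\mu(a)+\sum_{j>k}I(\sigma_se_j)=\int\sigma_s^2\,\big[m+3k-\mathrm{Ric}(\dot\gamma,\dot\gamma)\big]\,dt.\tag{6}$$

Now let $\gamma$ be as in (3). As $L\ge\pi$, a field supported in $[s,s+\pi]$ defines a periodic field with the same value of $I$. The quadratic form $e\mapsto I(\sigma_se)$ therefore has index at most $k$, and so it is nonnegative on a subspace $E\subset\mathbf R^m$ of codimension $k$. Choose $e_{k+1},\dots,e_m$ in $E$. By (4), every term on the left of (6) is then nonnegative. Integrating the right-hand side over $s\in[0,L]$ gives (3).

We also need the borderline case. *Suppose that (1) holds with $c=m+3k$, where $1\le k\le m$. Then every closed geodesic of length $L\ge\pi$ and index at most $k$ has the following properties.*

(a) *$L=\pi$, and the index equals $k$.*

(b) *For a fixed subspace $E$ of codimension $k$ and all $t$, one has $R(t)=1$ on $E$ and $R(t)=4$ on $E^\perp$.*

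(c) *The holonomy is $-1$ on $E$ and $+1$ on $E^\perp$.*

We call such a closed geodesic *standard*. By (b) and (c), all its normal Jacobi fields are periodic. Together with $\dot\gamma$ they span the null space of the energy Hessian, which thus has dimension $2n-1$.

To verify (a)–(c), note that the right-hand side of (6) is continuous and nonnegative in $s$, while by (1) its integral over $[0,L]$ is nonpositive. So all terms on the left vanish, for every $s$ and the corresponding $E$. For $e\in E^\perp$ and $a\in[0,\pi/2]$ we get $I(\tau_{s+a}e)=0$. By (4), $\tau_{s+a}e$ is a Jacobi field on its support, whence $R=4$ on $E^\perp$ throughout $[s,s+\pi]$.

It follows that $I$ is negative definite on the $k$-dimensional space $\sigma_sE^\perp$. The index is therefore $k$, and $I\ge0$ on periodic fields $I$-orthogonal to that space. Any such field with $I=0$ lies in the null space, and so is a smooth periodic Jacobi field. This applies to $\sigma_se$ for $e\in E$, and shows that $R=1$ and the holonomy is $-1$ on $E$. It also applies to $(\tau_s-\tau_{s+\pi/2})e$ for $e\in E^\perp$. Smoothness of the latter field at $t=s$ forces $L=\pi$ and holonomy $+1$ on $E^\perp$. Finally, $E$ does not depend on $s$, since the intervals $[s,s+\pi]$ overlap.

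## §2. Standard geodesics and the loop space

Assume (1) with $c=m+3k$, where $1\le k\le m$. Let $\Lambda$ be the space of $H^1$ loops $\mathbf R/\pi\mathbf Z\to M$. Let $\Lambda^-\subset\Lambda$ be the set on which the functional $\frac12\int_0^\pi|\dot\gamma|^2dt-\frac\pi2$ is negative. Loops in $\Lambda^-$ have length less than $\pi$. The aim of this section is the following assertion, in which $\mathbf F$ is any field.

$$\textit{If } H_j(\Lambda,\Lambda^-;\mathbf F)\ne0\textit{ for some }j\le k,\textit{ then every unit vector is tangent to a standard geodesic.}\tag{7}$$

We use the usual approximation by geodesic polygons [13]. Given $b>0$, choose a multiple $N$ of $4$ so large that, for $h=\pi/N$, the number $[h(2b+\pi)]^{1/2}$ is less than the injectivity radius. Put
$$F(x)=\frac1{2h}\sum_{i\in\mathbf Z/N}d(x_i,x_{i+1})^2-\frac\pi2,\qquad X=\{x\in M^N:F(x)<b\}.$$
Then $F:X\to[-\pi/2,b)$ is smooth and proper, and its sublevel sets are homotopy equivalent to those in $\Lambda$. Its nonconstant critical points are closed geodesics with equally spaced vertices, and have the same index and nullity as in $\Lambda$. A closed geodesic of length $L$ has $F=(L^2-\pi^2)/(2\pi)$.

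Near a critical point of index $\lambda$ with $F=0$, the splitting lemma [9] provides smooth coordinates $(y,z,\xi)$, centered at that point, with $y\in\mathbf R^\lambda$ and
$$F=-|y|^2+|z|^2+f(\xi),\tag{8}$$
where the $2$-jet of $f$ at $0$ vanishes. The critical point need not be isolated. At a standard geodesic, $\lambda=k$ and $\xi\in\mathbf R^{2n-1}$. We first show:

$$\textit{At a standard geodesic, if } f\ge0\textit{ near }0,\textit{ then } f=0\textit{ near }0.\tag{9}$$

*Proof of (9).* For small $\xi$, consider the polygon $x=(0,0,\xi)$ and put $\eta=f(\xi)+|df(\xi)|$. All constants below are independent of $\xi$.

Let $v_i=h^{-1}\exp_{x_i}^{-1}x_{i+1}$. The components of the gradient of $F$ are the jumps of the velocity at the vertices, so these jumps are $O(\eta)$. Since $F(x)=\frac h2\sum(|v_i|^2-1)$, it follows that $|v_i|=1+O(\eta)$. Let $\gamma$ be the geodesic with $\dot\gamma(0)=v_0/|v_0|$. Smoothness of the geodesic flow gives, with distances taken in $TM$,
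$$\mathrm{dist}\big(\dot\gamma(ih),v_i\big)=O(\eta)\quad(0\le i\le2N),\qquad \mathrm{dist}\big(\dot\gamma(t+\pi),\dot\gamma(t)\big)=O(\eta)\quad(0\le t\le\pi).\tag{10}$$
We choose the parallel frame along $\gamma$ to depend continuously on $\xi$.

Let $s\in\{0,\pi/4,\pi/2,3\pi/4\}$, and let $W$ be a normal field along $\gamma$ supported in $[s,s+\pi]$. Define $\widehat W\in T_xX$ by transporting the vectors $W(ih)$, for $s\le ih<s+\pi$, to the points $x_i$ along shortest geodesics. Write $\widehat W_y,\widehat W_z,\widehat W_\xi$ for its components in the coordinates (8).

Consider the covariant Hessian of $d^2/(2h)$ at $(\gamma(ih),\gamma(ih+h))$. Its value on a pair of vectors is the index form of the Jacobi field with those end values, and this Jacobi field minimizes the index form. Summing over the edges, and using (10) and $W(s)=W(s+\pi)=0$, we get
$$\mathrm{Hess}\,F(\widehat W,\widehat W)\le I(W)+C\eta\sup|W|^2 .\tag{11}$$
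The covariant Hessian differs from the coordinate Hessian by $O(|dF|)=O(\eta)$. Thus, by (8),
$$D^2f(\widehat W_\xi,\widehat W_\xi)\le I(W)+C\eta\sup|W|^2\qquad\text{whenever }\widehat W_y=0.\tag{12}$$

Let $T\in T_xX$ be obtained in the same way from the vectors $\dot\gamma(ih)$, $0\le i<N$. The pair $(\dot\gamma(ih),\dot\gamma(ih+h))$ lies in the null space of the Hessian of $d^2$. Hence $\mathrm{Hess}\,F(T,\cdot)=O(\eta)$, and so
$$D^2f(T_\xi,T_\xi)=O(\eta).\tag{13}$$

We next construct fields to which (12) applies. At $\xi=0$, the null space of $\mathrm{Hess}\,F$ is the $\xi$-space. The linear map $e\mapsto(\widehat{\sigma_se})_y$ then vanishes on $E$, because $\sigma_se$ is a periodic Jacobi field for $e\in E$. By (11) this map is injective on $E^\perp$, where $I(\sigma_se)$ is negative definite. So, for small $\xi$, its kernel $E_s$ has codimension $k$, and $E_s\to E$ as $\xi\to0$.

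At $\xi=0$, the map $e\mapsto(\widehat{\tau_{s+\pi/2}e})_y$ is injective on $E^\perp$ as well. Indeed, $W=\tau_{s+\pi/2}e$ is then a broken Jacobi field with breaks at vertices, and $I(W)=0$. If $\widehat W_y=0$, then (8) and (11) give $\widehat W_z=0$. Hence $W$ is a smooth Jacobi field, which forces $e=0$.

Consequently, for small $\xi$ and each $e\in E_s^\perp$, there is a unique $e'\in E_s^\perp$ such that $W=\tau_se-\tau_{s+\pi/2}e'$ has $\widehat W_y=0$. At $\xi=0$ one has $e'=e$, so we may assume that $|e'|^2\le2|e|^2$.

Choose orthonormal bases $e_1,\dots,e_k$ of $E_s^\perp$ and $e_{k+1},\dots,e_m$ of $E_s$, continuous in $\xi$, and set
$$W_{s,j}=(8k)^{-1/2}\big(\tau_se_j-\tau_{s+\pi/2}e_j'\big)\quad(j\le k),\qquad W_{s,j}=\sigma_se_j\quad(j>k).$$
By (4), the form $e\mapsto I(\tau_{s+\pi/2}e)$ is nonnegative. Its value at $e_j'$ is therefore at most twice its trace on $E_s^\perp$, and
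$$\sum_{j\le k}I(W_{s,j})\le\tfrac14\sum_{j\le k}\big[I(\tau_se_j)+I(\tau_{s+\pi/2}e_j)\big]\le\sum_{j\le k}\int I(\tau_{s+a}e_j)\,d\mu(a).$$
With $\ell=(\mathcal L_wg)(\dot\gamma,\dot\gamma)$, relations (6) and (1) now give
$$\sum_{j=1}^mI(W_{s,j})\le\int\sigma_s^2\,\ell\,dt .$$
The functions $\sin^2(t-s)$, for our four values of $s$, add up to $2$. Hence, by (10),
$$\sum_{s,j}I(W_{s,j})\le2\int_0^\pi\ell\,dt+O(\eta)=4\,g(w,\dot\gamma)\Big|_0^\pi+O(\eta)=O(\eta).\tag{14}$$

Let $A(\xi)=\sum u\otimes u$, where $u$ runs through $T_\xi$ and the $\xi$-components of all the $\widehat W_{s,j}$. At $\xi=0$ these vectors span the null space, since they account for $\dot\gamma$, for $e\sin t$ and $e\cos t$ with $e\in E$, and for $e\sin2t$ and $e\cos2t$ with $e\in E^\perp$. So $A$ is bounded and uniformly positive definite near $0$. By (12)–(14),
$$A^{\alpha\beta}\,\partial_\alpha\partial_\beta f\ \le\ C\,(|df|+f).$$
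The term $C|df|$ can be written as the derivative of $f$ along a bounded vector field. As $f\ge0$ and $f(0)=0$, Hopf's strong maximum principle [7, Theorem 3.5] yields (9). ∎

*Proof of (7).* All coefficients are in $\mathbf F$. Choose $b$ so large that $H^j(X,\{F<0\})\ne0$.

By §1, every critical point with $F>0$ has index greater than $k$. This persists under $C^2$-small perturbations of $F$ on compact sets. Morse theory thus gives $H^i(X,\{F<\varepsilon\})=0$ for $i\le k$ and every regular value $\varepsilon\in(0,b)$. By the exact sequence of a triple, $H^j(X,\{F<0\})$ injects into
$$\varinjlim_{\varepsilon\to0}H^j(\{F<\varepsilon\},\{F<0\})=H^j(Y;\mathcal C).\tag{15}$$
Here $Y=F^{-1}(0)$, which is compact, and $\mathcal C$ is the restriction to $Y$ of the local cohomology complex $R\Gamma_{\{F\ge0\}}\mathbf F_X$. The equality in (15) is the continuity of sheaf cohomology over neighborhoods of a compact set [12, Chapter II]. The stalk at $p\in Y$ of the cohomology sheaf $\mathcal H^i$ of $\mathcal C$ is the direct limit of $H^i(B,B\cap\{F<0\})$ over neighborhoods $B$ of $p$.

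These stalks vanish at regular points. At a critical point, whose index $\lambda$ is at least $k$ by §1, use (8). Take $B=\{|y|<\rho,\ |z|<\rho,\ \xi\in D\}$, where $D$ is a ball about $0$ on which $f<\rho^2$, and put $D^-=D\cap\{f<0\}$. Shrinking $z$ retracts $B\cap\{F<0\}$ onto the set
$$\{(y,\xi):\xi\in D,\ f(\xi)<|y|^2<\rho^2\}.$$
This set is covered by its open subsets $\{y\ne0\}$ and $\{\xi\in D^-\}$. These subsets and their intersection have the homotopy types of $S^{\lambda-1}$, $D^-$ and $S^{\lambda-1}\times D^-$, with the inclusions corresponding to the projections. So the set is homotopy equivalent to the join $S^{\lambda-1}*D^-$. Therefore $H^i(B,B\cap\{F<0\})$ vanishes for $i<\lambda$, and also for $i=\lambda$ unless $D^-$ is empty.

Thus $\mathcal H^i=0$ for $i<k$. As (15) is nonzero, we conclude that $j=k$ and that $\mathcal H^k$ has a nonzero global section over $Y$. Let $Z$ be its support, a nonempty compact set.

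Every $p\in Z$ is a critical point of index $k$, hence a standard geodesic, and has $f\ge0$ near $0$. By (9), $F=-|y|^2+|z|^2$ near $p$. There $\mathcal H^k$ is the constant sheaf $\mathbf F$ on the critical manifold $\{y=z=0\}$, extended by zero. So $Z$ contains a neighborhood of $p$ in this $(2n-1)$-dimensional manifold.

The initial velocity maps $Z$ continuously and injectively into the unit tangent bundle of $M$, which is connected and has dimension $2n-1$. The image is compact, and it is open by invariance of domain. It is therefore the whole bundle. ∎

## §3. Proof of Theorem 1

The conjugate radius is finite, since otherwise $M$ would be diffeomorphic to $\mathbf R^n$. Rescale $g$ so that $r=\pi/2$, and put $k=q-1$, so that $1\le k\le m$. Then (2) reads $c\le m+3k$. We assume $c\ge m+3k$, and show that equality holds and $M$ is a rank-one symmetric space.

We first check the hypothesis of (7). Suppose that $M$ has a closed geodesic of length less than $\pi$. By Klingenberg's long homotopy lemma (see [1]), it cannot be joined to a constant loop through loops of length less than $2r=\pi$. Indeed, the two halves of such a loop, starting from its base point $p$, lift through $\exp_p$ to the open ball of radius $r$. The property that the lifts end at the same point is open and closed. It holds for constant loops and fails for closed geodesics. So $\Lambda^-$ is disconnected, while $\Lambda$ is connected, and $H_1(\Lambda,\Lambda^-;\mathbf F)\ne0$.

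If there is no such closed geodesic, the inclusion $M\subset\Lambda^-$ of the constant loops is a homotopy equivalence. These loops form a section of the fibration $\Lambda\to M$, so that $\pi_j(\Lambda,M)\cong\pi_{j+1}M$. The Hurewicz theorem gives $H_k(\Lambda,M;\mathbf Z)\cong\pi_qM$, a nonzero finitely generated group. Hence $H_k(\Lambda,\Lambda^-;\mathbf F)\ne0$ for a suitable field $\mathbf F$.

In either case, (7) shows that all geodesics are standard. By (b), $(\nabla_vR)(\cdot,v)v=0$ for every $v$, which is equivalent to $\nabla R=0$ (see [3, Chapter 2]). Also by (b), the sectional curvatures lie in $[1,4]$ and $\mathrm{Ric}=(m+3k)g$. Thus $M$ is a rank-one symmetric space. Integrating the trace of (1) over $M$ gives $c\le m+3k$, as required.

Conversely, a compact simply connected rank-one symmetric space with maximal sectional curvature $4$ has $r=\pi/2$ and $\mathrm{Ric}=(n+3q-4)g$. It therefore gives equality in (2). ∎

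## §4. Comments

We first derive the two corollaries.

In Corollary 2, $\pi_1M$ is finite by Wylie's theorem [16], which asserts this for every complete manifold satisfying (1). The universal covering is thus compact, and it has the same conjugate radius. If it is not a homotopy sphere, Poincaré duality gives $q\le n/2$. Then (2) yields $r^2\le(5n-8)\pi^2/(8n-8)$, with equality only for the three projective planes. A homotopy sphere is homeomorphic to $S^n$ by the theorems of Smale, Freedman and Perelman.

For the last assertion of Corollary 2, note that the case $k=0$ of (3) makes no use of the conjugate radius. After rescaling, it shows that a shortest noncontractible loop has length at most $\pi\sqrt{(n-1)/c}=\pi$, as in [6]. So $M$ is simply connected once its injectivity radius exceeds $\pi/2$. Moreover, $r$ is at least the injectivity radius, and $(5n-8)/(8n-8)<5/8$.

In Corollary 3, normalize $r=\pi/2$ and take $k=1$. If there were a closed geodesic shorter than $\pi$, the argument of §3 would make $M$ a rank-one symmetric space with maximal curvature $4$. Such a space has no closed geodesic shorter than $\pi$. The assertion follows, since the injectivity radius is the smaller of $r$ and half the length of a shortest closed geodesic.

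Our hypotheses do not bound the sectional curvature. On the unit sphere, take normal coordinates $x$ and a cutoff function $\chi$ equal to $1$ near $x=0$. Multiply the metric by $e^{2u}$, where $u=-\delta\chi\cdot(|x|^2+\varepsilon^2)^{3/4}$. Uniformly in small $\varepsilon$, one has $\|u\|_{C^1}=O(\delta)$ and $\mathrm{Hess}\,u\le O(\delta)$, while the curvature changes by $O(\delta|x|^{-1/2})$, which is integrable along geodesics. Hence $\mathrm{Ric}\ge n-1-O(\delta)$ and $r\ge\pi-O(\delta)$. Yet the curvature at $x=0$ tends to infinity as $\varepsilon\to0$.

Two features of the proof have precedents. Averaging the index forms of translated sine functions is the device behind Green's theorem [8]. The propagation statement (9) is in the spirit of Bourguignon's result [4] that a locally length-minimizing closed geodesic forces a hyperkähler four-manifold to be flat.

Finally, some questions remain unsettled. The threshold in Corollary 2 is optimal for $n=4,8,16$, where it equals $\pi/\sqrt2$, $\pi\sqrt{4/7}$ and $\pi\sqrt{3/5}$. We do not determine the optimal threshold for other $n\ge5$. The best constant valid in all dimensions is located only between $\pi\sqrt{3/5}\approx0.775\pi$ and $\pi\sqrt{5/8}\approx0.791\pi$. Nothing is claimed about the diffeomorphism type of the spheres.
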